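\documentclass[11pt,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mer}{\mathrm{m}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[On the exponent $1/2$ for 3D Euler]{On the exponent $1/2$ for incompressible 3D Euler, without self-similarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a finite energy solution of 3D Euler blows up at time $T_*$, and that its vorticity gradient grows no faster than $(T_*-t)^{-1-\gamma}$. Constantin, Ignatova and Vicol proved that $\gamma\geq 2/5$, and they reached $\gamma\geq 1/2$ for certain exactly self-similar flows. We prove that $\gamma\geq 1/2$ for every axisymmetric solution, assuming neither a profile nor a Type~I bound. If $\gamma=1/2$, a definite amount of circulation must collapse onto the axis. In the absence of symmetry, we prove that $\gamma\geq 1/2$ outside a meager set of data in $L^2\cap B^2_{\infty,1}$. Both results have counterparts for H\"older seminorms of every order.
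\end{abstract}

\maketitle

\section{Introduction}

A singularity has a size, and conservation laws limit how large it can be. If vorticity of magnitude $(T_*-t)^{-1}$ fills a ball of radius $\ell$, then this ball carries kinetic energy $\ell^5(T_*-t)^{-2}$ and circulation $\ell^2(T_*-t)^{-1}$. Bounded energy asks for $\ell\lesssim (T_*-t)^{2/5}$, and bounded circulation asks for $\ell\lesssim (T_*-t)^{1/2}$. The second restriction is the harder one to justify. Kelvin's theorem is about material loops, and a small round loop at a late time may have started out very long. In this paper we establish it for two classes of flows about which no self-similarity is assumed.

We study the incompressible Euler equations on $\R^3$,
\begin{equation}\label{eq:Euler}
\partial_t\omega+u\cdot\nabla\omega=\omega\cdot\nabla u,\qquad \nabla\cdot u=0,\qquad \omega=\nabla\times u.
\end{equation}
A \emph{solution} on $[0,T_*)$ is always a velocity in $C([0,T_*);L^2)\cap L^\infty_{\rm loc}([0,T_*);C^{1,\alpha})$, for some $\alpha\in(0,1)$. Each divergence free datum in $L^2\cap C^{1,\alpha}$ launches a unique maximal solution, which conserves energy. If its lifespan $T_*$ is finite we say that it \emph{blows up}, and in that case
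\begin{equation}\label{eq:BKM}
\int_0^{T_*}\|\omega(t)\|_{L^\infty}\,dt=\infty;
\end{equation}
see \cite{BKM84} and \cite[Chapter 7]{BCD11}. Blowup occurs for axisymmetric $C^{1,\alpha}$ data \cite{Elgindi21,Shkoller26,Chen26}. Singularities from smooth data have recently been constructed by OpenAI and in \cite{ABC26}; see also \cite{Zheng26}.

For $\mu=k+\beta$, with $k\geq0$ an integer and $\beta\in(0,1]$, let
\[
[f]_\mu:=\sup_{x\neq y}\frac{|\nabla^kf(x)-\nabla^kf(y)|}{|x-y|^\beta}.
\]
For integer $\mu$ this is comparable to $\|\nabla^\mu f\|_{L^\infty}$. Our only hypothesis on the singularity is the upper bound
\begin{equation}\label{eq:rate}
\sup_{t\in[0,T_*)}(T_*-t)^{1+\mu\gamma}\,[\omega(t)]_\mu<\infty .
\end{equation}
It holds if $\omega=(T_*-t)^{-1}\Omega\bigl(x/(T_*-t)^\gamma,t\bigr)$ with $[\Omega(\cdot,t)]_\mu$ bounded, whether the profile $\Omega$ is steady, periodic in similarity time, or neither.

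Constantin, Ignatova and Vicol \cite[Theorem 2.1]{CIV26a}, building on \cite{Constantin94}, proved that \eqref{eq:rate} with $\mu=1$ forces $\gamma\geq2/5$. Ingimarson and Kukavica \cite{IK26} obtained the pointwise bound $\|\nabla^k\omega(t)\|_{L^\infty}\gtrsim(T_*-t)^{-1-2k/5}$; see \cite{CP12} for Sobolev norms. The importance of $1/2$, and its origin in circulation, are central themes of \cite{CIV26a}: below this value viscosity would be a perturbation. That paper proves $\gamma\geq1/2$ for exactly self-similar profiles which are either outgoing or axisymmetric. Hou and Yang \cite{HY26} then excluded $\gamma=1/2$ for smooth, exactly self-similar, axisymmetric profiles. In \cite{CIV26b} the profile is dispensed with for the axisymmetric Navier--Stokes equations. There one zooms in at a length much larger than the parabolic one, the swirl disappears in the limit, and the remaining vorticity is transported by a field with a Type~I Lipschitz bound.

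Our main result is that for axisymmetric solutions \eqref{eq:rate} \emph{alone} forces $\gamma\geq1/2$, for every $\mu>0$; see Theorem~\ref{thm:axi}. At $\gamma=1/2$ we obtain a scale invariant lower bound in terms of the circulation which reaches the axis. For Lipschitz initial vorticity with bounded $ru_\theta$, it suffices to impose \eqref{eq:rate} on the curl of the swirl; see Theorem~\ref{thm:swirl}.

The difficulty is that \eqref{eq:rate} is not a Type~I bound. For $\mu=1$ and $\gamma$ near $1/2$, interpolation with the energy allows the vorticity to grow almost like $(T_*-t)^{-15/14}$. Conservation of $ru_\theta$ improves this for $\omega_r$ and $\omega_z$, but not for $\omega_\theta$. We therefore estimate the velocity first. The swirl creates $\omega_\theta$ mostly in a thin tube around the axis, and we show that the velocity induced by this tube at any later time is at most \emph{linear} in the distance that particles have traveled. The resulting inequality closes exactly up to $\gamma=1/2$. Controlling vortex stretching through radial displacement is classical for flows without swirl \cite[Section 4.3]{MB02}, and our Lemma~\ref{lem:tube} is a relative of the velocity bound of Feng and \v{S}ver\'ak \cite{FS15}.

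Without symmetry, we prove that $\gamma\geq1/2$ for all data outside a meager subset of $L^2\cap B^{1+\mu}_{\infty,1}$; see Theorem~\ref{thm:generic}. The exponent now arises because the vorticity is at most quadratic in the gradient of the inverse flow map \cite{Constantin01}. We exploit this with short waves whose wave vector is orthogonal to the vorticity, as Vasseur and Vishik \cite{VV20} did to prove linear instability of blowup. Converting Lagrangian deformation into growth of H\"older norms goes back to Koch \cite{Koch02}; for related Baire category arguments in two dimensions see \cite{DEJ24}.

Two questions are not settled here. We do not prove $\gamma\geq1/2$ for \emph{every} smooth datum without symmetry, and in the axisymmetric case we do not exclude $\gamma=1/2$ when the constant in \eqref{eq:rate} is large.

Throughout, $C$ and $c$ denote positive constants depending only on $\mu$, and $\nu:=\min\{\mu,1\}$. We use the standard Littlewood--Paley estimate
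\begin{equation}\label{eq:LP}
\Bigl|\int f\psi\,dx\Bigr|\leq C\kappa^{-\mu}[f]_\mu\|\psi\|_{L^1},
\end{equation}
valid for Schwartz functions $\psi$ with Fourier support in $\{\kappa/2\leq|\eta|\leq2\kappa\}$.

\section{On axisymmetric blowup with finite kinetic energy}

In cylindrical coordinates $(r,\theta,z)$ we write
\[
v=u_\theta\vec e_\theta,\qquad u^\mer=u_r\vec e_r+u_z\vec e_z,\qquad \omega^\mer=\omega_r\vec e_r+\omega_z\vec e_z .
\]
If $\mathsf R$ is the reflection in a plane containing the axis, the meridional part of an axisymmetric field $f$ is $\frac12(f+\mathsf Rf\circ\mathsf R)$. Thus each part is as regular as the whole, and $[\omega^\mer]_\mu\leq[\omega]_\mu$. The fields $v$ and $u^\mer$ are divergence free, with curls $\omega^\mer$ and $\omega_\theta\vec e_\theta$. The horizontal part of a continuous axisymmetric field vanishes on the axis.

The flow leaves the axis invariant, and along trajectories off the axis \eqref{eq:Euler} gives
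\begin{equation}\label{eq:axi}
\frac{D}{Dt}(ru_\theta)=0,\qquad \frac{D}{Dt}\Bigl(\frac{\omega_\theta}{r}\Bigr)=-\frac hr,\qquad\text{where}\quad h:=\frac{2u_\theta\omega_r}{r}.
\end{equation}
We measure the circulation which collapses onto the axis by
\[
\Gamma_*:=\lim_{\rho\to0^+}\ \sup\bigl\{|ru_\theta(x,t)|\colon r\leq\rho,\ T_*-\rho\leq t<T_*\bigr\}.
\]
By \eqref{eq:axi}, $\Gamma_*\leq\|ru_{0,\theta}\|_{L^\infty}$.

\begin{theorem}\label{thm:axi}
For every $\mu>0$ there exists $c_\mu>0$ with the following property. Let $u$ be an axisymmetric solution which blows up at time $T_*$, and assume that
\[
\Lambda:=\limsup_{t\to T_*^-}\,(T_*-t)^{1+\mu/2}\,[\omega(t)]_\mu<\infty .
\]
Then $\Gamma_*<\infty$ and
\begin{equation}\label{eq:main}
\Lambda\,\Gamma_*^{\mu/2}\geq c_\mu .
\end{equation}
In particular, if an axisymmetric solution blows up and satisfies \eqref{eq:rate}, then $\gamma\geq1/2$.
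\end{theorem}

\begin{remark}
We record three consequences.
\begin{itemize}[leftmargin=2em]
\item[(a)] For axisymmetric data, the hypotheses of \cite[Theorem 2.1]{CIV26a} imply $\gamma\geq1/2$. If $ru_{0,\theta}$ is bounded, then
\[
\limsup_{t\to T_*^-}\,(T_*-t)^{3/2}\|\nabla\omega(t)\|_{L^\infty}\geq c\,\|ru_{0,\theta}\|_{L^\infty}^{-1/2}.
\]
The constant does not depend on the energy.
\item[(b)] For $\|\nabla^k\omega\|_{L^\infty}$, the rate $1+2k/5$ of \cite{IK26} improves to $1+k/2$. Our bound holds along a sequence of times, whereas theirs holds at every time.
\item[(c)] If $\Gamma_*=0$, then $\gamma=1/2$ is excluded as well.
\end{itemize}
\end{remark}

The lower bound on $\gamma$ is already visible in the swirl.

\begin{theorem}\label{thm:swirl}
Let $u$ be an axisymmetric solution which blows up at time $T_*$. Assume that $\omega_0$ is Lipschitz and that $ru_{0,\theta}$ is bounded. If
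\[
\sup_{t\in[0,T_*)}(T_*-t)^{1+\gamma}\,[\omega^\mer(t)]_1<\infty,
\]
then $\gamma\geq1/2$.
\end{theorem}

Some assumption on $\omega_0$ beyond H\"older continuity is needed here, in view of the swirl-free singularities of \cite{Shkoller26}.

\subsection{Interpolation}

\begin{lemma}\label{lem:interp}
Let $f$ be a bounded divergence free field, and let $k$ be an integer with $0\leq k<1+\mu$. For every $\lambda>0$,
\[
\|\nabla^kf\|_{L^\infty}\leq C\lambda^{-3-k}\sup_x\|f\|_{L^1(B_\lambda(x))}+C\lambda^{1+\mu-k}[\nabla\times f]_\mu .
\]
\end{lemma}

\begin{proof}
Split $f$ smoothly at frequency $1/\lambda$. The low frequency part is the convolution of $f$ with a Schwartz function at scale $\lambda$, which gives the first term. By the Biot--Savart law and \eqref{eq:LP}, the dyadic piece of $\nabla^kf$ at frequency $\kappa$ is bounded by $C\kappa^{k-1-\mu}[\nabla\times f]_\mu$. Summing over dyadic $\kappa\gtrsim1/\lambda$ gives the second term.
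\end{proof}

\begin{lemma}\label{lem:swirl}
Assume that at some time, for some $G,\lambda>0$, we have $|u_\theta|\leq G/r+G/\lambda$ and $[\omega^\mer]_\mu\leq G\lambda^{-2-\mu}$. Then, with $\sigma=G\lambda^{-2}$,
\[
|u_\theta|\leq C\sigma\min\{r,\lambda\},\qquad |\omega^\mer|\leq C\sigma,\qquad |\omega_r|\leq C\sigma\min\{1,(r/\lambda)^\nu\}.
\]
\end{lemma}

\begin{proof}
The integral of $1/r$ over any ball of radius $\lambda$ is at most $C\lambda^2$. Hence Lemma~\ref{lem:interp} gives $\|\nabla^kv\|_{L^\infty}\leq C\sigma\lambda^{1-k}$ for $0\leq k<1+\mu$. The first two bounds follow from $k=0,1$, since $v$ vanishes on the axis. The field $\omega_r\vec e_r$ also vanishes on the axis, so that $|\omega_r|\leq r^\nu[\omega^\mer]_\nu$. Finally $[\omega^\mer]_\nu\leq C\sigma\lambda^{-\nu}$, by hypothesis when $\mu\leq1$ and by the case $k=2$ when $\mu>1$.
\end{proof}

\subsection{The velocity induced by a displaced tube}

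The next lemma is the geometric core of the argument. The factor $r(y)$ accounts for vortex stretching, and the point is that the bound is linear in $D$.

\begin{lemma}\label{lem:tube}
Let $\Phi$ be a volume preserving homeomorphism of $\R^3$ which commutes with rotations about the axis and moves no point by more than $D$. For $\rho>0$ let $E=\Phi(\{r\leq\rho\})$. Then
\[
\int_E\frac{r(y)}{|x-y|^2}\,dy\leq C\rho\,(\rho+D)\qquad\text{for all }x\in\R^3 .
\]
\end{lemma}

\begin{proof}
Put $R=\rho+D$, so that $r\leq R$ on $E$. For $H\geq R$, the preimage of $E_H:=E\cap\{|z-z(x)|\leq H\}$ lies in a cylinder of radius $\rho$ and height $4H$. Therefore
\begin{equation}\label{eq:volume}
|E_H|\leq4\pi\rho^2H .
\end{equation}
The sets $E_{2^{j+1}R}\setminus E_{2^jR}$, $j\geq0$, thus contribute at most
\[
\sum_{j\geq0}\frac{R\cdot 8\pi\rho^2\,2^jR}{(2^jR)^2}=16\pi\rho^2 .
\]

On $E_R$ we first integrate in the angle. Let $(r,z)$ be the meridional coordinates of $y$, and let $d_\pm^2=(r\pm r(x))^2+(z-z(x))^2$. Then
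\[
\int_0^{2\pi}\frac{d\theta}{|x-y|^2}=\frac{2\pi}{d_-d_+}\leq\frac{2\pi}{r\,d_-}.
\]
The set $E_R$ is axisymmetric; let $S$ be its meridional section. We split $S$ according to whether $d_-\leq\rho$ or not, and use \eqref{eq:volume} on the second piece:
\[
\int_{E_R}\frac{r(y)}{|x-y|^2}\,dy\leq2\pi\iint_S\frac{r\,dr\,dz}{d_-}\leq4\pi^2R\rho+\frac{|E_R|}{\rho}\leq CR\rho .\qedhere
\]
\end{proof}

Let $\Phi_{s,t}$ be the flow map of $u$ from time $s$ to time $t$. It satisfies the hypotheses of Lemma~\ref{lem:tube} with
\[
D=D(s,t):=\int_s^tU(\tau)\,d\tau,\qquad U(t):=\|u(t)\|_{L^\infty}.
\]
For a scalar function $f$, and for $y$ off the axis, define
\[
(\mathcal T_{s,t}f)(y):=\frac{r(y)}{r(\Phi_{s,t}^{-1}y)}\,f(\Phi_{s,t}^{-1}y).
\]
The second equation in \eqref{eq:axi} then reads
\begin{equation}\label{eq:Duhamel}
\omega_\theta(t)=\mathcal T_{t_0,t}\,\omega_\theta(t_0)-\int_{t_0}^t\mathcal T_{s,t}\,h(s)\,ds .
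\end{equation}

Fix $\rho_0>0$. We apply Lemma~\ref{lem:tube} to the image of each shell $\{\rho/2<r\leq\rho\}$, with $\rho=2^{-j}\rho_0$ and $j\geq0$. On the image of $\{r>\rho_0\}$, the quotient in the definition of $\mathcal T_{s,t}$ is at most $1+D/\rho_0$. Adding these contributions, we find that for all $x$
\begin{equation}\label{eq:shells}
\int_{B_1(x)}\frac{|\mathcal T_{s,t}f(y)|}{|x-y|^2}\,dy\leq C\sum_{\rho=2^{-j}\rho_0}(\rho+D)\sup_{\rho/2<r\leq\rho}|f|+4\pi\Bigl(1+\frac D{\rho_0}\Bigr)\sup_{r>\rho_0}|f| .
\end{equation}

The left side is the quantity which controls the velocity. Indeed, let $\mathcal E$ be the Newtonian kernel multiplied by a cutoff which is supported in $B_1$ and equals $1$ near the origin. Then $-\Delta\mathcal E=\delta_0+g$ with $g\in C_c^\infty$. Convolving the identity $-\Delta u^\mer=\nabla\times(\omega_\theta\vec e_\theta)$ with $\mathcal E$, and using conservation of energy, we get
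\begin{equation}\label{eq:BS}
|u^\mer(x,t)|\leq C\int_{B_1(x)}\frac{|\omega_\theta(y,t)|}{|x-y|^2}\,dy+C\|u_0\|_{L^2}.
\end{equation}

\subsection{A bound for the velocity}

The hypotheses of the following proposition involve only the swirl.

\begin{proposition}\label{prop:velocity}
There exist $\eps_\mu\in(0,1]$ and $C_\mu>0$, depending only on $\mu$, such that the following holds. Let $u$ be an axisymmetric solution on $[0,T_*)$, with $T_*<\infty$. Let $G>0$ and $0<\eps\leq\eps_\mu$, and set
\begin{equation}\label{eq:ell}
\ell(t):=\bigl(G(T_*-t)/\eps\bigr)^{1/2}.
\end{equation}
Assume that there are $\rho_0,M_0>0$ such that, for all $t$ close to $T_*$,
\begin{equation}\label{eq:hyp}
|u_\theta|\leq G/r\ \text{ on }\{r\leq\rho_0\},\qquad |u_\theta|\leq M_0\ \text{ on }\{r>\rho_0\},\qquad [\omega^\mer(t)]_\mu\leq G\ell(t)^{-2-\mu}.
\end{equation}
Then $\limsup_{t\to T_*^-}\ell(t)U(t)\leq C_\mu G$.
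\end{proposition}

\begin{proof}
Fix $t_0<T_*$ such that \eqref{eq:hyp} holds and $M_0\leq G/\ell(t)$ on $[t_0,T_*)$. We write $M$ for constants which may depend on the solution and on all parameters, but not on time. Let
\[
\sigma(t):=\frac{G}{\ell(t)^2}=\frac{\eps}{T_*-t}.
\]

Lemma~\ref{lem:swirl} applies with $\lambda=\ell$. It gives $|u_\theta|\leq CG/\ell$ and, together with the first two bounds in \eqref{eq:hyp},
\[
|h|\leq C\sigma^2\min\bigl\{(r/\ell)^\nu,(\ell/r)^2\bigr\}\quad\text{for }r\leq\rho_0,\qquad |h|\leq M\sigma\quad\text{for }r>\rho_0 .
\]
Summing geometric series, we see that for $f=h(s)$ the right side of \eqref{eq:shells} is at most
\[
C\sigma(s)^2\bigl(\ell(s)+D(s,t)\bigr)+M\sigma(s)\bigl(1+D(s,t)\bigr).
\]
For $f=\omega_\theta(t_0)$ we have $|f|\leq M\min\{r^\alpha,1\}$, so the right side of \eqref{eq:shells} is at most $M(1+D(t_0,t))$. We insert \eqref{eq:Duhamel} into \eqref{eq:BS} and add the bound for $u_\theta$. The result is
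\begin{equation}\label{eq:linear}
U(t)\leq\frac{CG}{\ell(t)}+C\int_{t_0}^t\sigma(s)^2\bigl(\ell(s)+D(s,t)\bigr)\,ds+M\bigl(1+D(t_0,t)\bigr)\bigl(1+|\log(T_*-t)|\bigr),
\end{equation}
which is a linear inequality for $U$.

By direct integration and by Fubini's theorem, respectively,
\[
\int_{t_0}^t\sigma^2\ell\,ds\leq\frac{2\eps G}{\ell(t)},\qquad \int_{t_0}^t\sigma(s)^2D(s,t)\,ds\leq\eps^2\int_{t_0}^t\frac{U(\tau)}{T_*-\tau}\,d\tau .
\]
Set $W=\ell U/G$ and $W^*(t)=\sup_{[t_0,t]}W$, which is finite for $t<T_*$. Since $1/\ell$ is integrable, $D(t_0,t)\leq MW^*(t)$. Multiplying \eqref{eq:linear} by $\ell(t)/G$ we obtain
\begin{equation}\label{eq:W}
W(t)\leq C_1+C_1\eps^2(T_*-t)^{1/2}\int_{t_0}^t\frac{W(\tau)\,d\tau}{(T_*-\tau)^{3/2}}+o(1)\bigl(1+W^*(t)\bigr)
\end{equation}
as $t\to T_*^-$, where $C_1$ depends only on $\mu$.

Choose $\eps_\mu$ so that $2C_1\eps_\mu^2\leq1/4$. The second term on the right of \eqref{eq:W} is then at most $W^*(t)/4$. Thus $W(t)\leq C_1+1+W^*(t)/2$ for all $t$ close to $T_*$, and $W$ is bounded on $[t_0,T_*)$. We may now take the upper limit in \eqref{eq:W}. The last term tends to zero, and so does the contribution to the second term of any interval $[t_0,t_1]$ with $t_1<T_*$. Hence $\limsup W\leq C_1+\frac14\limsup W$, and the proposition holds with $C_\mu=2C_1$.
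\end{proof}

\subsection{The lower bounds}

\begin{proof}[Proof of Theorem~\ref{thm:axi}]
We apply Lemma~\ref{lem:interp} to $u$, with $k=0$ and $\lambda=(T_*-t)^{1/2}$. Since $\Lambda<\infty$ and the energy is conserved, this gives $U(t)=O((T_*-t)^{-3/4})$. Hence $D_*:=\int_0^{T_*}U\,dt$ is finite, and conservation of $ru_\theta$ along trajectories implies
\[
|ru_\theta|\leq(r+D_*)\|u_0\|_{L^\infty}.
\]
It follows that $\Gamma_*<\infty$, and that $u_\theta$ is bounded on $\{r>\rho_0\}\times[0,T_*)$ for every $\rho_0>0$.

Let $\eps\leq\eps_\mu$, to be chosen in terms of $\mu$ alone, and suppose that $\Lambda\Gamma_*^{\mu/2}<\eps^{1+\mu/2}$. Pick $G>\Gamma_*$ such that $\Lambda G^{\mu/2}<\eps^{1+\mu/2}$, and define $\ell$ by \eqref{eq:ell}. For $t$ close to $T_*$ we have
\[
[\omega^\mer(t)]_\mu\leq[\omega(t)]_\mu\leq G\ell(t)^{-2-\mu}.
\]
By the definition of $\Gamma_*$, the first bound in \eqref{eq:hyp} holds when $\rho_0$ is small. Proposition~\ref{prop:velocity} therefore gives $U\leq2C_\mu G/\ell$ near $T_*$.

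We use Lemma~\ref{lem:interp} once more, with $k=1$ and $\lambda=\ell$:
\[
\|\nabla u(t)\|_{L^\infty}\leq\frac{CU(t)}{\ell(t)}+C\ell(t)^\mu[\omega(t)]_\mu\leq\frac{C_2G}{\ell(t)^2}=\frac{C_2\,\eps}{T_*-t},
\]
where $C_2$ depends only on $\mu$. Take $\eps=\min\{\eps_\mu,1/(2C_2)\}$. Integrating \eqref{eq:Euler} along trajectories yields $\|\omega(t)\|_{L^\infty}=O((T_*-t)^{-1/2})$, which contradicts \eqref{eq:BKM}. This proves \eqref{eq:main} with $c_\mu=\eps^{1+\mu/2}$.

Finally, \eqref{eq:rate} with $\gamma<1/2$ would give $\Lambda=0$, which \eqref{eq:main} does not allow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:swirl}]
Suppose that $\gamma<1/2$. Increasing $\gamma$ if necessary, we may assume $\gamma>0$. Put $\lambda(t)=(T_*-t)^{(1+\gamma)/3}$, and choose $G>0$ so large that $|ru_\theta|\leq G$ and $[\omega^\mer]_1\leq G\lambda^{-3}$ on $[0,T_*)$. As before, $M$ denotes constants independent of time.

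Since $(1+\gamma)/3<1/2$, the hypotheses of Proposition~\ref{prop:velocity} hold with $\mu=1$, $\rho_0=1$ and $M_0=G$. Hence $U(t)\leq M(T_*-t)^{-1/2}$, and
\[
D(s,t)\leq M(T_*-s)^{1/2}\leq M\lambda(s).
\]
By Lemma~\ref{lem:swirl},
\[
|\omega^\mer|\leq M\lambda^{-2},\qquad |h|\leq M\lambda^{-4}\min\{1,r/\lambda\}.
\]
A particle at distance $r$ from the axis at time $s$ stays within distance $r+M\lambda(s)$ of it afterwards. Consequently $|\mathcal T_{s,t}h(s)|\leq M\lambda(s)^{-4}$. In the same way, $|\omega_{0,\theta}|\leq M\min\{1,r\}$ gives $|\mathcal T_{0,t}\,\omega_{0,\theta}|\leq M$. From \eqref{eq:Duhamel} with $t_0=0$ we conclude that
\[
\int_0^{T_*}\|\omega(t)\|_{L^\infty}\,dt\leq M\int_0^{T_*}\bigl(1+\lambda(s)^{-2}+(T_*-s)\lambda(s)^{-4}\bigr)\,ds .
\]
The right side is finite because $\gamma<1/2$. This contradicts \eqref{eq:BKM}.
\end{proof}

\section{On generic blowup without symmetry}

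Fix $\mu>0$, and let $\XX_\mu$ be the Banach space of divergence free fields in $L^2\cap B^{1+\mu}_{\infty,1}$. Its norm controls $[u]_{1+\mu}$, also when $\mu$ is an integer, and smooth fields are dense in it. For instance, $\XX_1$ lies between $L^2\cap C^{2,\alpha}$ and $L^2\cap C^2$. This regularity persists on the whole lifespan, with
\begin{equation}\label{eq:persist}
\|u(t)\|_{\XX_\mu}\leq C\|u_0\|_{\XX_\mu}\exp\Bigl(C\int_0^t\|u(s)\|_{W^{1,\infty}}\,ds\Bigr);
\end{equation}
see \cite[Chapter 7]{BCD11}.

\begin{theorem}\label{thm:generic}
Let $\mu>0$. The set of data in $\XX_\mu$ whose solution blows up and satisfies \eqref{eq:rate} for some $\gamma<1/2$ is meager in $\XX_\mu$.
\end{theorem}

\begin{remark}
The scope of this statement is as follows.
\begin{itemize}[leftmargin=2em]
\item[(a)] With $\mu=1$, it says that \cite[Theorem 2.1]{CIV26a} holds with $1/2$ in place of $2/5$ on a residual subset of $\XX_1$.
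\item[(b)] By Baire's theorem, a blowup which persists with the rate \eqref{eq:rate} on a nonempty open subset of $\XX_\mu$ has $\gamma\geq1/2$. The constant in \eqref{eq:rate} need not be uniform on that set.
\item[(c)] The topology is tied to the order $\mu$. We make no claim about an individual smooth datum, or about genericity in the $C^\infty$ topology.
\end{itemize}
\end{remark}

\subsection{Dependence on the data}\label{sec:dependence}

Let the data $u_0^K$ be bounded in $\XX_\mu$ and converge in $L^2$ to $u_0\in\XX_\mu$. Let $t$ be smaller than the lifespan of $u_0$. Then for large $K$ the solutions $u^K$ exist on $[0,t]$, are bounded in $L^\infty(0,t;\XX_\mu)$, and converge to $u$ in $L^\infty(0,t;W^{1,\infty})$.

To see this, note that the energy estimate for the difference gives
\[
\|u^K(s)-u(s)\|_{L^2}\leq\|u_0^K-u_0\|_{L^2}\exp\Bigl(\int_0^t\|\nabla u\|_{L^\infty}\,d\tau\Bigr),\qquad s\leq t,
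\]
while $u^K$ exists. As long as $\|u^K-u\|_{W^{1,\infty}}\leq1$, estimate \eqref{eq:persist} bounds $u^K$ in $\XX_\mu$ uniformly in $K$. Interpolating between the two bounds shows that $\|u^K-u\|_{W^{1,\infty}}$ tends to zero, and a continuity argument finishes the proof. In particular, the flow maps and their gradients converge.

\subsection{Transport of a short wave}

\begin{proposition}\label{prop:wave}
Let $u_0\in\XX_\mu$ be nonzero, let $t>0$ be smaller than its lifespan, and let $\delta>0$. There exist data $u_0^K$ such that $\|u_0^K-u_0\|_{\XX_\mu}\leq\delta$, such that $u_0^K\to u_0$ in $L^2$ as $K\to\infty$, and such that
\[
\liminf_{K\to\infty}\,[\omega^K(t)]_\mu\geq c\,\delta\Bigl(\frac{\|\omega(t)\|_{L^\infty}}{\|\omega_0\|_{L^\infty}}\Bigr)^{1+\mu/2}.
\]
\end{proposition}

\begin{proof}
Choose a label $a$ such that $|\omega(\Phi_{0,t}(a),t)|\geq\frac12\|\omega(t)\|_{L^\infty}$, and put $F_*=\nabla\Phi_{0,t}(a)$. By the Cauchy formula, $\omega(\Phi_{0,t}(a),t)=F_*\omega_0(a)$. Thus $\omega_0(a)\neq0$, and $b=\omega_0(a)/|\omega_0(a)|$ satisfies
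\begin{equation}\label{eq:stretch}
|F_*b|\geq\frac{\|\omega(t)\|_{L^\infty}}{2\|\omega_0\|_{L^\infty}}.
\end{equation}
Let $\xi_1,\xi_2$ be orthonormal vectors with $\xi_1\times\xi_2=b$. Since $\det F_*=1$, we have $F_*^{-T}\xi_1\times F_*^{-T}\xi_2=F_*b$. Hence one of the two vectors, which we call $\xi$, satisfies
\begin{equation}\label{eq:xi}
\xi\cdot b=0,\qquad |F_*^{-T}\xi|\geq|F_*b|^{1/2}.
\end{equation}

\smallskip\noindent\emph{The perturbation.}
Fix a real Schwartz function $\varphi$ with Fourier support in the unit ball and with $\varphi(0)=\int\varphi=1$. For $K\geq2$ define
\[
\phi_K(a+y)=K^{-2-\mu}\,\nabla\times\bigl(b\,\varphi(y)\cos(K\xi\cdot y)\bigr).
\]
This field has Fourier support in $\{K-1\leq|\eta|\leq K+1\}$, and its $L^2$ and $L^\infty$ norms are at most $CK^{-1-\mu}$. So $\|\phi_K\|_{\XX_\mu}\leq C_0$, with $C_0$ depending only on $\mu$. We set $u_0^K=u_0+\delta C_0^{-1}\phi_K$. Since $\xi\cdot b=0$, we have, uniformly in $y$,
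\begin{equation}\label{eq:curlphi}
\nabla\times\phi_K(a+y)=K^{-\mu}\,b\,\varphi(y)\cos(K\xi\cdot y)+O(K^{-1-\mu}).
\end{equation}
Section~\ref{sec:dependence} applies to these data. Below, $B$ denotes constants which depend on $u_0$, $t$ and $\delta$, but not on $K$ or on the parameter $L$ introduced shortly.

\smallskip\noindent\emph{A moving frame.}
Let $X(s)$ be the trajectory of $u^K$ starting at $a$, and let $F(s)$ be the gradient of the flow map of $u^K$ at this label. Then $|F|+|F^{-1}|\leq B$ on $[0,t]$, and $F(t)\to F_*$ as $K\to\infty$. Define
\begin{align*}
\tilde\omega(y,s)&=F^{-1}\omega^K(X+Fy,s),\\
\tilde u(y,s)&=F^{-1}\bigl(u^K(X+Fy,s)-u^K(X,s)-\nabla u^K(X,s)Fy\bigr).
\end{align*}
Both fields are divergence free, and $[\tilde u]_{1+\mu}+[\tilde\omega]_\mu\leq B$. At $y=0$ the field $\tilde u$ vanishes together with its gradient, while $\tilde\omega$ takes the time independent value $w:=\omega_0^K(a)$. Note that $w\cdot\xi\to0$ as $K\to\infty$. In these variables \eqref{eq:Euler} becomes, in the sense of distributions,
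\begin{equation}\label{eq:frame}
\partial_s\tilde\omega=\nabla\times(\tilde u\times\tilde\omega)=w\cdot\nabla\tilde u+\nabla\times\bigl(\tilde u\times(\tilde\omega-w)\bigr).
\end{equation}

For $L\geq2$ we introduce a test function and the corresponding amplitude,
\[
\psi(y)=e^{-iK\xi\cdot y}\,(K/L)^3\varphi(Ky/L),\qquad Z(s)=K^\mu\int\tilde\omega(y,s)\,\psi(y)\,dy\in\mathbb C^3 .
\]
The Fourier support of $\psi$ lies in the ball with center $-K\xi$ and radius $K/L$. Since $\omega_0\in B^\mu_{\infty,1}$, its dyadic piece at frequency $K$ is $o(K^{-\mu})$ in $L^\infty$. Together with \eqref{eq:curlphi}, this shows that for fixed $L$
\begin{equation}\label{eq:Z0}
Z(0)\to\frac{\delta}{2C_0}\,b\qquad\text{as }K\to\infty .
\end{equation}

\smallskip\noindent\emph{The amplitude is almost conserved.}
We test \eqref{eq:frame} against $\psi$. For the first term on the right we integrate by parts and use \eqref{eq:LP} with exponent $1+\mu$:
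\[
\Bigl|\int(w\cdot\nabla\tilde u)\,\psi\,dy\Bigr|\leq BK^{-1-\mu}\|w\cdot\nabla\psi\|_{L^1}\leq BK^{-\mu}\bigl(|w\cdot\xi|+L^{-1}\bigr).
\]

For the second term we expand at $y=0$. The field $\tilde u$ is a polynomial whose terms have degrees in $[2,1+\mu)$, plus a remainder bounded by $B|y|^{1+\mu}$. The field $\tilde\omega-w$ is a polynomial whose terms have degrees in $[1,\mu)$, plus a remainder bounded by $B|y|^\mu$. Both polynomials are zero if $\mu\leq1$, and their coefficients are bounded by $B$. Therefore $\tilde u\times(\tilde\omega-w)$ differs from a polynomial by at most
\[
B\bigl(|y|^{1+\mu+\nu}+|y|^{1+2\mu}\bigr).
\]
All moments of $\nabla\psi$ vanish, and $\int|y|^m|\nabla\psi|\,dy\leq C_{m,L}K^{1-m}$. So the second term contributes at most $B_LK^{-\mu-\nu}$, with $B_L$ independent of $K$. Integrating over $[0,t]$, we arrive at
\begin{equation}\label{eq:Zt}
\limsup_{K\to\infty}|Z(t)-Z(0)|\leq B/L .
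\end{equation}

\smallskip\noindent\emph{Back to physical variables.}
At time $t$ we have
\[
FZ(t)=K^\mu\int\omega^K(X+x,t)\,\psi(F^{-1}x)\,dx .
\]
The function $\psi\circ F^{-1}$ has $L^1$ norm $\|\varphi\|_{L^1}$. If $L\geq2|F||F^{-1}|$, its Fourier support lies in $\{\kappa/2\leq|\eta|\leq2\kappa\}$, where $\kappa=K|F^{-T}\xi|$. Hence \eqref{eq:LP} gives
\[
|F^{-T}\xi|^\mu\,|FZ(t)|\leq C\,[\omega^K(t)]_\mu .
\]
We let $K\to\infty$ and then $L\to\infty$. By \eqref{eq:Z0} and \eqref{eq:Zt},
\[
\liminf_{K\to\infty}\,[\omega^K(t)]_\mu\geq c\,\delta\,|F_*^{-T}\xi|^\mu\,|F_*b| .
\]
The proposition now follows from \eqref{eq:xi} and \eqref{eq:stretch}.
\end{proof}

\subsection{The category argument}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
For $n\geq3$ put $\gamma_n=\frac12-\frac1n$. Let $A_n$ be the set of data in $\XX_\mu$ whose solution blows up at a time $T_*\leq n$ and satisfies
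\begin{equation}\label{eq:An}
[\omega(t)]_\mu\leq n\,(T_*-t)^{-1-\mu\gamma_n}\qquad\text{for all }t\in[0,T_*).
\end{equation}
The set in the theorem is the union of the $A_n$. We show that each $A_n$ is closed and has empty interior.

Let $u_0^K\in A_n$ be bounded in $\XX_\mu$ and converge in $L^2$ to $u_0\in\XX_\mu$. Denote the lifespans by $T_K$ and $T_*$. We claim that $T_K\to T_*$. Section~\ref{sec:dependence} gives $T_*\leq\liminf T_K\leq n$. Suppose that $T_K\geq T_*+\tau$ along a subsequence, for some $\tau>0$. Then \eqref{eq:An}, conservation of energy and Lemma~\ref{lem:interp} bound $\omega^K$ on $\R^3\times[0,T_*)$, uniformly along this subsequence. The limit $\omega$ is then bounded as well, contrary to \eqref{eq:BKM}. This proves the claim. Since $[\,\cdot\,]_\mu$ is lower semicontinuous under uniform convergence, \eqref{eq:An} passes to the limit. In particular $A_n$ is closed.

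Suppose now that $A_n$ contains the closed ball of radius $\delta$ about some $u_0$, and let $T_*$ be the lifespan of $u_0$. Fix $t\in(0,T_*)$. The data provided by Proposition~\ref{prop:wave} belong to $A_n$, and by the previous paragraph their lifespans converge to $T_*$. Applying \eqref{eq:An} to them, we obtain
\[
c\,\delta\Bigl(\frac{\|\omega(t)\|_{L^\infty}}{\|\omega_0\|_{L^\infty}}\Bigr)^{1+\mu/2}\leq n\,(T_*-t)^{-1-\mu\gamma_n}.
\]
This holds for every $t\in(0,T_*)$, with the same $\delta$. Because $1+\mu\gamma_n<1+\mu/2$, it makes $\|\omega(t)\|_{L^\infty}$ integrable on $[0,T_*)$, which contradicts \eqref{eq:BKM}. Hence $A_n$ has empty interior.
\end{proof}

\end{document}
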